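\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{reduction}{Reduction}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{A Tight $\Theta(\log(\mathrm{rank})/\log\log(\mathrm{rank}))$ Bound\\ for the Secretary Problem on $p$-Systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matroid secretary conjecture was recently proved by Singla (2026). Matroids are the independence systems on which the greedy algorithm is optimal, and $p$-systems are those on which it is a $p$-approximation. It is natural to ask whether $p$-systems also admit a competitive ratio that depends only on $p$.

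We show that they do not, and determine the correct order of the ratio. For every fixed $p>1$, it is $\Theta(\log(\mathrm{rank})/\log\log(\mathrm{rank}))$. The lower bound holds even for known independent weight distributions, so it also rules out constant-factor prophet inequalities and online contention resolution schemes. Our algorithms build on the bucketing of weight classes by Feldman, Svensson and Zenklusen. We also show that their $O(\log\log(\mathrm{rank}))$ guarantee extends beyond matroids, to $p\leq 1+\mathrm{rank}^{-c}$ for any constant $c>0$.
\end{abstract}

\section{Introduction}

In the secretary problem, weighted elements are presented in uniformly random order, and each must be accepted or rejected on the spot. If only one element may be accepted, the heaviest can be caught with probability $1/e$~\cite{Dyn}. Applications to online auctions call for accepting many elements, subject to a constraint. The constraint is an \emph{independence system} $(N,\cI)$, that is, a nonempty family $\cI\subseteq 2^N$ of \emph{independent} sets that is closed under taking subsets. An algorithm is \emph{$\alpha$-competitive} if it selects an independent set of expected weight at least $w(\OPT)/\alpha$, where $\OPT$ is an independent set of maximum weight. We write $\rho$ for an upper bound on the \emph{rank}, the largest size of an independent set.\footnote{In asymptotic statements we take $\rho\geq4$. Logarithms are in base $2$ unless indicated otherwise. Our algorithms do not know $\rho$.}

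Babaioff, Immorlica and Kleinberg~\cite{BIK} showed that general independence systems admit no constant ratio, and conjectured that matroids do. Their $O(\log\rho)$ bound for matroids was improved to $O(\sqrt{\log\rho})$~\cite{CL} and then to $O(\log\log\rho)$ by Lachish~\cite{Lac} and by Feldman, Svensson and Zenklusen~\cite{FSZ}. The conjecture was proved this year by Singla~\cite{Sin}, and the optimal constant followed soon afterwards~\cite{Hua,ABHHMS}.

The standard relaxation of a matroid is a $p$-system. A \emph{base} of $X\subseteq N$ is an inclusion-wise maximal independent subset of $X$. In a \emph{$p$-system}, the sizes of any two bases of any set differ by a factor of at most $p$. Equivalently, the greedy algorithm is a $p$-approximation for every choice of weights~\cite{Jen,KH}. Matroids are the case $p=1$. Matchings are $2$-systems, and intersections of $p$ matroids are $p$-systems. Offline, passing from matroids to $p$-systems costs a factor that depends only on $p$. Is the same true online?

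The threshold algorithm of~\cite{BIK} adapts to $p$-systems with ratio $O(p\log\rho)$. The hard instances of~\cite{BIK} do not apply when $p$ is fixed, because their ratio is at most the value of $p$ for the instance. We know of no earlier bound for fixed $p>1$ that is sublogarithmic from above or superconstant from below. In this paper we close this gap.

\subsection{Known distributions and contention resolution}\label{sec:known}

The question remains interesting when the weights are drawn independently from known distributions, and the benchmark is $\E[w(\OPT)]$. If the algorithm may choose the order of the elements, then $p$-systems admit ratio $p+1$~\cite{Yan}. If the order is adversarial, a guarantee is called a \emph{prophet inequality}. Intersections of $p$ matroids admit one with ratio $O(p)$~\cite{KW}.

A closely related task is contention resolution. We are given a point $x$ in the convex hull of the independent sets, and each element $e$ is active independently with probability $x_e$. A scheme is \emph{$c$-balanced} if it keeps an independent set of active elements that contains each $e$ with probability at least $cx_e$. Offline, $p$-systems have $\Omega(1/p)$-balanced schemes~\cite{Yan,CVZ}. For intersections of $p$ matroids, such schemes exist even when the elements are revealed one at a time, in adversarial or in random order~\cite{OCRS,AW}. Our lower bound shows that these online results do not extend to $p$-systems.

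\subsection{Our results}

Our main result is as follows.

\begin{theorem}\label{thm:main}
For every fixed $p>1$, the best competitive ratio for the secretary problem on $p$-systems of rank at most $\rho$ is $\Theta(\log\rho/\log\log\rho)$.
\end{theorem}

It combines the next two theorems.

\begin{theorem}\label{thm:upper}
The secretary problem on $p$-systems has a polynomial-time algorithm with competitive ratio
\[
O\left(p+\frac{\log\rho}{\log(2+(\log\rho)/p)}\right).
\]
The algorithm knows only $p$ and $|N|$ in advance, and tests independence only on elements that have arrived.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $\eps\in(0,1]$ and every $\rho$, there are a $(1+\eps)$-system of rank at most $\rho$ and independent weight distributions on which every online algorithm has ratio $\Omega(\eps\log\rho/\log\log\rho)$. This holds when the order is uniformly random, even if the algorithm is told the system, the distributions and the order in advance.
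\end{theorem}

By averaging over the weights, Theorem~\ref{thm:lower} applies to the secretary problem. By averaging over the order, it applies to prophet inequalities. It also has the following consequence.

\begin{corollary}\label{cor:crs}
For every fixed $p>1$, there are $p$-systems of rank at most $\rho$ on which no online contention resolution scheme is better than $O(\log\log\rho/\log\rho)$-balanced, even in random order.
\end{corollary}

The ratio thus jumps from a constant at $p=1$ to nearly logarithmic at any fixed $p>1$. Our last result shows that an exact matroid is not needed for a small ratio. An algorithm is \emph{order-oblivious} if it first observes a random sample, and its guarantee holds for every order of the remaining elements. Such algorithms yield prophet inequalities from a single sample~\cite{AKW}.

\begin{theorem}\label{thm:near}
For $0<\eps\leq4^{-6}$, the secretary problem on $(1+\eps)$-systems has a polynomial-time order-oblivious algorithm with competitive ratio
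\[
O\left(\Big(1+\frac{\log\rho}{\log(1/\eps)}\Big)\cdot\log\log\min\{\rho,1/\eps\}\right).
\]
In particular, the ratio is $O(\log\log\rho)$ when $\eps\leq\rho^{-c}$ for a constant $c>0$.
\end{theorem}

We do not determine the optimal dependence on $\eps$ as $\eps\to0$, where Theorems~\ref{thm:lower} and~\ref{thm:near} are far apart. We also leave open whether the smaller class of $p$-extendible systems~\cite{Mes} admits a ratio that depends only on $p$.

\subsection{Further related results}

Feldman, Svensson and Zenklusen~\cite{Inter} give a framework for combining secretary algorithms over an intersection of matroids. MacRury, Nuti and Vondr\'ak~\cite{MNV} study prophet inequalities and contention resolution for matchoids. These settings come with a decomposition into matroids, which a $p$-system need not have.

For arbitrary independence systems, polylogarithmic ratios in terms of $|N|$ were obtained by Rubinstein~\cite{Rub}, and sharpened by Rubinstein and Singla~\cite{RS} and by Zhang~\cite{Zha}. We borrow from~\cite{RS} the principle that heavy elements should be decided first. Layered hard instances also appear in this line of work. The new requirement in our instance is that all bases of every set have nearly the same size.

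\subsection{A rough outline of our approach}

Section~\ref{sec:prelim} reduces the problem to $h=O(\log(p\rho))$ known weight classes. The idea that we take from~\cite{FSZ} is to group consecutive classes into \emph{buckets}, and to select greedily within a bucket as if it were unweighted. Two things must then be controlled: light elements should not block heavy ones in the same bucket, and different buckets should not block each other.

In a matroid, \cite{FSZ} separates the buckets by contracting a sample and restricting to its span. A $p$-system has no usable span, so in Section~\ref{sec:slots} we separate the buckets in time. Each bucket receives a short time slot, with heavier buckets first. Few elements are selected in a short slot, and in a $p$-system few elements block few others. This allows buckets of about $\log h$ classes, and the ratio drops from $h$ to $h/\log h$.

When $p$ is very close to $1$, spans can be partly recovered. In Section~\ref{sec:near} we keep the whole scheme of~\cite{FSZ}, including its random bucket length and its telescoping sum. Its analysis tracks the probability that an individual element is spanned, which here depends on the base used for the test. We replace these probabilities by expected rank differences, which all bases agree on up to a small error.

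Section~\ref{sec:lower} shows that, for fixed $p>1$, nothing beats separation in time. In our instance, the choice of heavy elements determines a random family of forbidden groups among the light ones. Selecting even a small share of the light elements leaves few possible heavy choices, and the heavy elements still to come fit none of them.

\section{Preliminaries and basic reductions}\label{sec:prelim}

Weights are nonnegative, and $w(X)=\sum_{e\in X}w(e)$. Let $r(X)$ be the largest size of an independent subset of $X$, and let $r(Z\mid X)=r(Z\cup X)-r(X)$. In a $p$-system, every base $I$ of $X$ satisfies $r(X)\leq p|I|$. Restricting a $p$-system to a subset of its elements gives a $p$-system.

We write $I+e$ for $I\cup\{e\}$. An independent set $I$ \emph{blocks} $e$ if $I+e\notin\cI$. In that case every independent superset of $I$ blocks $e$ as well. Our algorithms discard the elements blocked by the empty set.

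We use the equivalent model in which each element has an independent uniform arrival time in $[0,1]$. An algorithm that knows $|N|$ can generate these times by drawing $|N|$ uniform numbers and sorting them.

Following~\cite{FSZ}, an algorithm is \emph{aided} if it is given $W>0$ and an integer $h\geq1$ such that all weights lie in $(2^{-h}W,W]$. The \emph{weight classes} are then
\[
C_c=\{e\in N: 2^{-c}W<w(e)\leq 2^{1-c}W\},\qquad c=1,\dots,h .
\]
Thus $C_1$ is the heaviest class.

\begin{reduction}\label{red:aided}
Let $\alpha\geq1$ be a non-decreasing function. An $\alpha(h)$-competitive aided algorithm for $p$-systems yields a $16\,\alpha(\lceil\log(4p\rho)\rceil)$-competitive algorithm for $p$-systems. The transformation is efficient and preserves order-obliviousness.
\end{reduction}

This is a variant of a reduction in~\cite{FSZ}, and it is proved in Appendix~\ref{app:red}.

\section{Bucketing-based algorithm for all \texorpdfstring{$p$}{p}-systems}\label{sec:slots}

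\paragraph{Buckets and slots.}
Fix an integer $\ell\geq1$, and let $b=\lceil h/\ell\rceil$ and $\delta=1/(2b)$. For $i=1,\dots,b$, let $u_i=2^{-(i-1)\ell}W$. Bucket $B_i$ consists of the elements with weight in $(2^{-\ell}u_i,u_i]$, so it is a union of at most $\ell$ consecutive classes. Its \emph{slot} is the time interval $((i-1)\delta,i\delta]$. All slots end by time $1/2$.

\begin{algorithm}[ht]
\caption{One slot per bucket}\label{alg:slots}
Let $A\leftarrow\varnothing$.\\
\For{each arriving element $e$}{
\If{$e$ arrives in the slot of its own bucket \textbf{and} $A+e\in\cI$}{Add $e$ to $A$.}}
Return $A$.
\end{algorithm}

\paragraph{Analysis of performance guarantees.}
The output is independent by construction. Let $A_i$ denote the set $A$ at the end of slot $i$.

\begin{lemma}\label{lem:slot}
For every $e\in B_i$, we have $\Pr[e\in A]\geq\delta\,(1-2\Pr[A_i\text{ blocks }e])$.
\end{lemma}
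\begin{proof}
Let $A'$ be the set selected by the end of slot $i$ when $e$ is removed from the input. It does not depend on the arrival time of $e$. Until $e$ arrives, the runs with and without $e$ coincide. Hence $e$ is selected whenever it arrives in slot $i$ and $A'$ does not block it, and so
\[
\Pr[e\in A]\geq\delta\,(1-\Pr[A'\text{ blocks }e]).
\]
If $e$ arrives after time $1/2$, then $A_i=A'$. Therefore $\Pr[A_i\text{ blocks }e]\geq\frac12\Pr[A'\text{ blocks }e]$.
\end{proof}

\begin{lemma}\label{lem:slotratio}
Algorithm~\ref{alg:slots} is $(2\lceil h/\ell\rceil+4p\,2^\ell)$-competitive.
\end{lemma}
\begin{proof}
Let $X_i$ be the set of elements of $\OPT\cap B_i$ that $A_i$ blocks. Then $A_i$ is a base of $A_i\cup X_i$, and $X_i$ is independent. So $|X_i|\leq p|A_i|$ and $w(X_i)\leq p\,u_i|A_i|$. Summing Lemma~\ref{lem:slot} over $\OPT$ gives
\[
\E[w(A)]\geq\delta\,w(\OPT)-2\delta p\cdot\E\Big[\sum_{i=1}^b u_i|A_i|\Big].
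\]
A selected element $e\in B_k$ belongs to $A_i$ only for $i\geq k$. Its contribution to the last sum is therefore at most $2u_k\leq2^{\ell+1}w(e)$. It follows that $(1+4\delta p\,2^\ell)\,\E[w(A)]\geq\delta\,w(\OPT)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $\ell=\max\{1,\lfloor\frac12\log(h/p)\rfloor\}$. Then $\ell=\Omega(\log(2+h/p))$ and $p2^\ell\leq2p+\sqrt{ph}$. The ratio in Lemma~\ref{lem:slotratio} is thus $O(p+h/\log(2+h/p))$, which is increasing in $h$. Now apply Reduction~\ref{red:aided}. If $p\leq\rho$, then $\lceil\log(4p\rho)\rceil=O(\log\rho)$. Otherwise $\lceil\log(4p\rho)\rceil=O(p)$, and the ratio is $O(p)$.
\end{proof}

\section{Bucketing-based algorithm for near-matroids}\label{sec:near}

In this section the input is a $(1+\eps)$-system. We first treat an aided instance with $\ell$ classes $C_1,\dots,C_\ell$, where $\eps\leq4^{-\ell-5}$. Let $\eta=\eps\,r(N)$. The next lemma says that $r$ behaves like the rank function of a matroid, up to an additive error of $\eta$.

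\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item[(a)] If $I$ is a base of $X$, then $|I|\leq r(X)\leq|I|+\eta$.
\item[(b)] If $X\subseteq Y$, then $r(Z\mid Y)\leq r(Z\mid X)+\eta$ for every $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $r(X)\leq(1+\eps)|I|$ and $|I|\leq r(N)$. For (b), take an independent $I\subseteq X$ of size $r(X)$. Extend it to a base $I'$ of $Y$, and then to a base $I''$ of $Y\cup Z$. Since $I'$ is maximal in $Y$, we have $I''\setminus I'\subseteq Z\setminus Y$. Hence $I\cup(I''\setminus I')$ is an independent subset of $X\cup Z$, and
\[
r(Z\mid X)\geq|I''|-|I'|\geq r(Y\cup Z)-\eta-r(Y).\qedhere
\]
\end{proof}

\paragraph{Weight classes and buckets.}
Write $C_{\leq t}$ for the union of the classes $C_c$ with $1\leq c\leq\min\{t,\ell\}$. Let $m=\lceil\log(\ell+1)\rceil$. As in~\cite{FSZ}, we draw $\tau$ uniformly from $\{1,\dots,m\}$ and a shift $\Delta$ uniformly from $\{0,\dots,2^\tau-1\}$. Put $t_i=i2^\tau-\Delta$, and let
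\[
B_i=C_{\leq t_i}\setminus C_{\leq t_{i-1}}\qquad(i\geq1).
\]
A fair coin decides whether the odd or the even buckets are \emph{open}.

\paragraph{Algorithmic overview.}
The algorithm observes a sample $S$ that contains each element independently with probability $1/2$. Let $S_i=S\cap C_{\leq t_i}$. For each bucket $B_i$ it computes a base $G_i$ of $S_{i-1}$. This base reserves room for the heavier buckets.

Next, it defines which elements of a class $C_c$ in bucket $B_i$ are \emph{admissible}. If $t_{i+1}>\ell$, then all elements of $C_c\setminus S$ are. Otherwise, the algorithm computes a base $F_c$ of $S_{i+1}$ in two steps. It takes a base of $S_{i+1}\setminus C_c$, and extends it greedily by the elements of $S\cap C_c$ in random order. An element of $C_c\setminus S$ is then admissible if $F_c$ blocks it. We write $Y_c$ for the set of admissible elements of $C_c$.

\begin{algorithm}[ht]
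\caption{Near-matroid algorithm for $\ell$ classes}\label{alg:near}
Draw the buckets, observe $S$, and compute the bases $G_i$ and $F_c$.\\
Let $A\leftarrow\varnothing$, and let $Z_i\leftarrow\varnothing$ for all $i$.\\
\For{each arriving element $e\notin S$, say $e\in B_i$}{
\If{$B_i$ is open \textbf{and} $e$ is admissible \textbf{and} $(G_i\cup Z_i)+e\in\cI$}{
Add $e$ to $Z_i$.\\
\lIf{$A+e\in\cI$}{add $e$ to $A$}}}
Return $A$.
\end{algorithm}

We call $Z=\bigcup_iZ_i$ the set of \emph{nominated} elements. The elements outside $S$ may arrive in any order.

\paragraph{Analysis of feasibility.}
In a matroid, $Z$ would be independent. Here it need not be, so the algorithm tests each nominated element once more. This last test rejects few elements.

\begin{lemma}\label{lem:feas}
The set $A$ is independent, and $|Z\setminus A|\leq5\ell^2\eta$.
\end{lemma}
\begin{proof}
Fix a nonempty open bucket $B_i$, and let $Z'=\bigcup_{k<i}Z_k$. Consider a class $C_c$ in an open bucket $B_k$ with $k<i$. Then $k\leq i-2$, so $t_{k+1}\leq t_{i-1}<\ell$ and the base $F_c$ is defined. Since $F_c$ blocks all of $Y_c$, it is a base of $S_{k+1}\cup Y_c$. Lemma~\ref{lem:approx}(a) gives $r(Y_c\mid S_{k+1})\leq\eta$. By Lemma~\ref{lem:approx}(b), $r(Y_c\mid X)\leq2\eta$ for every $X\supseteq S_{i-1}$.

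The set $Z'$ is covered by at most $\ell$ such sets $Y_c$. Adding them to $S_{i-1}$ one at a time shows that $r(Z'\mid S_{i-1})\leq2\ell\eta$. Since $G_i\cup Z_i$ is independent,
\begin{align*}
r(Z_i\mid Z')&\geq r(Z_i\mid S_{i-1}\cup Z')-\eta\\
&\geq |G_i|+|Z_i|-r(S_{i-1})-2\ell\eta-\eta\;\geq\;|Z_i|-(2\ell+2)\eta .
\end{align*}
There are at most $\ell$ nonempty buckets, so summing gives $r(Z)\geq|Z|-\ell(2\ell+2)\eta$. Finally, $A$ is a base of $Z$, and hence $|A|\geq r(Z)-\eta$.
\end{proof}

\paragraph{Analysis of performance guarantees.}
For $c\leq t\leq\ell$, define
\[
\varphi_c(t)=\E\big[r\big(S\cap C_c\;\big|\;(S\cap C_{\leq t})\setminus C_c\big)\big],
\]
and let $\varphi_c(t)=0$ for $t>\ell$. These quantities take the place of the span probabilities in~\cite{FSZ}. They are nonnegative, and Lemma~\ref{lem:approx}(b) gives
\begin{equation}\label{eq:mono}
\varphi_c(t')\leq\varphi_c(t)+\eta\qquad\text{for }c\leq t\leq t'.
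\end{equation}

\begin{lemma}\label{lem:class}
Fix the buckets, and let $C_c$ be a class in an open bucket $B_i$. Then
\[
\E[|Z\cap C_c|]\geq\varphi_c(t_i)-\varphi_c(t_{i+1})-3\eta .
\]
\end{lemma}

We first derive the guarantee of the algorithm from this lemma.

\begin{lemma}\label{lem:nearratio}
If $\eps\leq4^{-\ell-5}$, then Algorithm~\ref{alg:near} is $32m$-competitive.
\end{lemma}
\begin{proof}
Fix a class $C_c$, and let $a_j=c+2^j-1$. Then $a_0=c$ and $a_m>\ell$. Condition on $\tau$, and let $B_i$ be the bucket of $C_c$. The difference $t_i-c$ is uniform on $\{0,\dots,2^\tau-1\}$. So with probability $1/4$, the bucket is open and $t_i\leq a_{\tau-1}$. Moreover, $t_{i+1}\geq a_\tau$ always holds. Lemma~\ref{lem:class} and~\eqref{eq:mono} yield
\[
\E\big[|Z\cap C_c|\;\big|\;\tau\big]\geq\tfrac14\big(\varphi_c(a_{\tau-1})-\varphi_c(a_\tau)-5\eta\big).
\]
The average over $\tau$ telescopes, giving $\E[|Z\cap C_c|]\geq\varphi_c(c)/(4m)-5\eta/4$.

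Let $v_c=2^{-c}W$ for $c\leq\ell$, and let $v_{\ell+1}=0$. Summation by parts gives
\[
\sum_{c=1}^\ell v_c\varphi_c(c)=\sum_{c=1}^\ell(v_c-v_{c+1})\,\E[r(S\cap C_{\leq c})]
\geq\frac12\sum_{c=1}^\ell(v_c-v_{c+1})\,|\OPT\cap C_{\leq c}|\geq\frac{w(\OPT)}4 .
\]
Hence $\E[w(Z)]\geq w(\OPT)/(16m)-5\eta W/4$. By Lemma~\ref{lem:feas},
\[
\E[w(A)]\geq\frac{w(\OPT)}{16m}-7\ell^2\eta W .
\]
All weights exceed $2^{-\ell}W$, so $\eta W\leq\eps2^\ell w(\OPT)$. Using $m\leq\ell$ and $\ell^3\leq2^{\ell+2}$, we get
\[
32m\cdot7\ell^2\cdot\eps2^\ell\leq896\cdot4^\ell\eps\leq1 .
\]
The error term is therefore at most $w(\OPT)/(32m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Given an aided instance with $h$ classes, let $\ell=\min\{h,\lfloor\log_4(1/\eps)\rfloor-5\}$. Split the classes into $\lceil h/\ell\rceil$ runs of at most $\ell$ consecutive classes. Choose one run uniformly at random, and apply Algorithm~\ref{alg:near} to it, ignoring all other elements. The optima of the runs add up to at least $w(\OPT)$. By Lemma~\ref{lem:nearratio}, the ratio is at most $32\lceil\log(\ell+1)\rceil\lceil h/\ell\rceil$. This is non-decreasing in $h$, so Reduction~\ref{red:aided} completes the proof.
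\end{proof}

One lemma is still owed.

\begin{proof}[Proof of Lemma~\ref{lem:class}]
Let $Y$ be the set of admissible elements of $B_i$. Whatever the arrival order, $G_i\cup Z_i$ ends as a base of $G_i\cup Y$. For the independent set $K=G_i\cup(Z_i\setminus C_c)$, Lemma~\ref{lem:approx}(a) therefore gives
\[
r(Y_c\mid K)\leq r(G_i\cup Y)-|K|\leq|Z\cap C_c|+\eta .
\]
The set $X=S_{i-1}\cup\big(B_i\setminus(S\cup C_c)\big)$ contains $K$. Let $L=C_c\setminus(S\cup Y_c)$. Adding one element raises the rank by at most one, so Lemma~\ref{lem:approx}(b) implies
\begin{equation}\label{eq:class}
r(C_c\setminus S\mid X)\leq r(Y_c\mid X)+|L|\leq|Z\cap C_c|+2\eta+|L| .
\end{equation}

Exchanging sampled and unsampled elements within $B_i$ preserves the distribution of $S$. Hence the pair $(C_c\setminus S,X)$ is distributed like $(S\cap C_c,\,S_i\setminus C_c)$. The left side of~\eqref{eq:class} thus has expectation at least $\varphi_c(t_i)$.

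It remains to show that $\E[|L|]\leq\varphi_c(t_{i+1})+\eta$. If $t_{i+1}>\ell$, then $L$ is empty. Otherwise we use the standard deferred-decision argument for a greedy algorithm run on a sample (see, e.g.,~\cite{KP}). Build the second part of $F_c$ by scanning all of $C_c$ in random order, revealing whether an element lies in $S$ only at its turn. Call an element \emph{eligible} if the set built so far does not block it.

Eligibility is decided before the element's own coin is revealed. So the expected numbers of eligible elements inside and outside $S$ are equal. Those inside $S$ form $F_c\cap C_c$. Every element of $L$ is eligible, because even the final $F_c$ does not block it. Finally, $F_c\setminus C_c$ is a base of $S_{i+1}\setminus C_c$. Therefore
\[
\E[|L|]\leq\E[|F_c\cap C_c|]\leq\E\big[r(S_{i+1})-r(S_{i+1}\setminus C_c)\big]+\eta=\varphi_c(t_{i+1})+\eta .\qedhere
\]
\end{proof}

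\section{Lower bound}\label{sec:lower}

\paragraph{Levels and weights.}
Fix $\eps\in(0,1]$ and an integer $h\geq2$. Let
\[
g=\lceil2/\eps\rceil+1,\qquad\beta=(2gh^2)^{2g},\qquad s_j=\beta^j .
\]
The ground set is a disjoint union of \emph{levels} $N_1,\dots,N_h$ with $|N_j|=hs_j$. Let $n=|N|$. Each element of $N_j$ is \emph{valuable} independently with probability $1/h$. It has weight $1/s_j$ if it is valuable, and weight $0$ otherwise.

\paragraph{Independent sets.}
For $j\geq2$, a \emph{history} for level $j$ is a sequence $(H_1,\dots,H_{j-1})$ with $H_i\subseteq N_i$ and $|H_i|=s_i$. For each history we fix a partition of $N_j$ into sets of size $g$, called the \emph{traps} of that history. Let $k_j=2gs_{j-1}$.

A set $A$ is independent if it has a \emph{certificate}. This is a sequence $(H_1,\dots,H_h)$ with $H_j\subseteq N_j$ and $|H_j|=s_j$ such that
\begin{enumerate}
\item[(i)] $A\cap N_j\subseteq H_j$ for every $j$, and
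\item[(ii)] for every $j\geq2$, the set $A\cap N_j$ contains at most $k_j$ traps of $(H_1,\dots,H_{j-1})$.
\end{enumerate}
A certificate for $A$ also certifies every subset of $A$, so this is an independence system. Its rank is at most $2\beta^h$, and every independent set has weight at most $h$.

The first two lemmata hold for any choice of the traps.

\begin{lemma}\label{lem:system}
The system is a $(1+\eps)$-system.
\end{lemma}
\begin{proof}
Let $I$ be a base of a set $X$, with certificate $(H_1,\dots,H_h)$, and write $I_j=I\cap N_j$. Let $j^*$ be the largest $j\geq2$ with $|I_j|\geq k_j$, or $j^*=1$ if there is none. Let $J$ be any independent subset of $X$. If $j^*\geq2$, then $J$ has at most $2s_{j^*-1}\leq|I|/g$ elements in the levels $j<j^*$.

Now fix $j\geq j^*$. We claim that $|J\cap N_j|\leq(1+\frac1{g-1})|I_j|$. This is clear if $|I_j|=s_j$, so suppose that $|I_j|<s_j$. For $e\in(X\cap N_j)\setminus I$, replace $H_j$ by a set of size $s_j$ containing $I_j+e$, and test the result as a certificate for $I+e$. Condition (i) holds. Condition (ii) is unchanged at every level $i<j$. It holds at every level $i>j$, since $|I_i|<k_i$ there.

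As $I$ is a base, condition (ii) must therefore fail at level $j$. So $j\geq2$, and $e$ is the only element outside $I$ in some trap of $(H_1,\dots,H_{j-1})$. These traps are disjoint, so there are at most $|I_j|/(g-1)$ such elements $e$. This proves the claim. Altogether,
\[
|J|\leq\Big(\frac1g+1+\frac1{g-1}\Big)|I|\leq(1+\eps)|I| .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:opt}
$\E[w(\OPT)]\geq h/3$.
\end{lemma}
\begin{proof}
Let $V_j$ be the number of valuable elements in $N_j$. It has mean $s_j$ and variance at most $s_j$, so $\E[\min\{V_j,s_j\}]\geq s_j-\sqrt{s_j}\geq s_j/2$. Choose each $H_j$ to contain $\min\{V_j,s_j\}$ valuable elements, and start from the set of these elements. For each $j\geq2$, delete one element from every trap of $(H_1,\dots,H_{j-1})$ that the set contains. The result is independent. Since $g\geq3$, it keeps at least two thirds of the weight.
\end{proof}

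We now choose the traps. Say that a history for level $j$ \emph{permits} a set $D\subseteq N_j$ if $D$ contains at most $k_j$ of its traps.

\begin{lemma}\label{lem:traps}
The traps can be chosen so that, for every $j\geq2$, every $D\subseteq N_j$ of size $s_j/h$ is permitted by fewer than $n$ histories.
\end{lemma}

\begin{lemma}\label{lem:online}
With the traps of Lemma~\ref{lem:traps}, every online algorithm has expected weight at most $10$, even if it knows all arrival times in advance.
\end{lemma}

Let us deduce the results of the introduction before proving these two statements.

\begin{proof}[Proof of Theorem~\ref{thm:lower} and Corollary~\ref{cor:crs}]
By Lemmata~\ref{lem:system}, \ref{lem:opt} and~\ref{lem:online}, the instance is a $(1+\eps)$-system on which every algorithm has ratio at least $h/30$. Take $h=\lfloor\gamma\eps\log\rho/\log\log\rho\rfloor$ for a small absolute constant $\gamma>0$. If $h<2$, the theorem is trivial, since every ratio is at least $1$. Otherwise $1/\eps\leq\log\rho$, and so $\log\beta=O(\eps^{-1}\log\log\rho)$. Hence $2\beta^h\leq\rho$ when $\gamma$ is small enough. This proves the theorem.

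For the corollary, let $x_e$ be the probability that $e$ is valuable and belongs to $\OPT$. Then $x$ lies in the convex hull of the independent sets, and $x_e\leq1/h$. Declare each valuable element $e$ active with probability $hx_e$, independently. A $c$-balanced online scheme then collects expected weight at least $c\,\E[w(\OPT)]$. Thus $c\leq30/h$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:upper} and from Theorem~\ref{thm:lower} with $\eps=\min\{1,p-1\}$.

\begin{proof}[Proof of Lemma~\ref{lem:traps}]
Choose the partitions of all histories independently and uniformly at random. Fix $j\geq2$, a history for level $j$, and a set $D\subseteq N_j$ of size $d=s_j/h$. Expose $d/(2g)$ traps one after another. In each step, take an unexposed element of $D$, and draw its $g-1$ partners one by one from the unexposed elements of $N_j$.

At most $d/2$ elements are ever exposed. So each partner lies in $D$ with conditional probability at least $(d/2)/|N_j|=1/(2h^2)$. The number of traps inside $D$ therefore stochastically dominates a binomial variable of mean
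\[
\mu=\frac{s_j}{2gh}\,(2h^2)^{1-g}\geq(2gh^2)^g\,s_{j-1}\geq32gh\,s_{j-1}.
\]
In particular, $k_j\leq\mu/2$. By the Chernoff bound, the history permits $D$ with probability at most $e^{-\mu/8}\leq e^{-12hs_{j-1}}$.

The levels before $j$ have at most $2hs_{j-1}$ elements, so there are at most $2^{2hs_{j-1}}$ histories for level $j$. By independence, the probability that some $n$ of them all permit $D$ is at most
\[
\big(2^{2hs_{j-1}}e^{-12hs_{j-1}}\big)^n\leq8^{-n}.
\]
There are at most $h2^n<8^n$ pairs $(j,D)$, so a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:online}]
We may assume that the algorithm selects only valuable elements. Let $A$ be its output. Let $\sigma_j$ be the time at which it selects its $(s_j/h)$-th element of $N_j$, with $\sigma_j=\infty$ if this never happens. When $\sigma_j<\infty$, let $D_j$ be the set of these $s_j/h$ elements. Divide $[0,1]$ into $h$ equal \emph{periods}, and consider two events.
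\begin{enumerate}
\item[(E1)] For every $j\geq2$ with $\sigma_j<\infty$, every history $(H_1,\dots,H_{j-1})$ that permits $D_j$, and every $i<j$, at most $2s_i/h$ valuable elements of $H_i$ arrive after time $\sigma_j$.
\item[(E2)] For every $i$, at most $2s_i/h$ valuable elements of $N_i$ arrive in each period.
\end{enumerate}

To bound the probability that (E1) fails, fix $j$. Condition on all arrival times, the coins of the algorithm, and the weights revealed up to time $\sigma_j$. This determines $D_j$, and hence the fewer than $n$ histories that permit it. The elements that have not arrived are still valuable independently with probability $1/h$. Each count in (E1) is therefore binomial with mean at most $s_i/h$. Each count in (E2) is binomial with mean $s_i/h$.

By the Chernoff bound, any one of these counts exceeds $2s_i/h$ with probability at most $e^{-\beta/(3h)}$. Since $n\leq2h\beta^h$, one of the two events fails with probability at most
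\[
2h^2n\,e^{-\beta/(3h)}\leq4h^3\beta^h\,e^{-\beta/(3h)}\leq1/h .
\]
The last step uses $\ln(4h^4\beta^h)\leq(h+1)\sqrt\beta\leq\beta/(3h)$. As $w(A)\leq h$ always holds, failures contribute at most $1$ to the expected weight.

Suppose now that both events hold, and let $(H_1,\dots,H_h)$ be a certificate for $A$. For each $i$, put $\kappa_i=\min\{1,\sigma_{i+1},\dots,\sigma_h\}$. Let $L_i$ be the length of the interval $(\sigma_i,\kappa_i]$, which is $0$ if the interval is empty. For $i<j$ we have $\kappa_i\leq\sigma_j$. So these intervals are pairwise disjoint, and $\sum_iL_i\leq1$. We count the elements of $A\cap N_i$ by their arrival time.
\begin{itemize}
\item At most $s_i/h$ of them arrive by time $\sigma_i$.
\item At most $2s_i/h$ arrive after time $\kappa_i$. Indeed, if $\kappa_i<1$, then $\kappa_i=\sigma_j$ for some $j>i$. The history $(H_1,\dots,H_{j-1})$ permits $D_j\subseteq A$, and $A\cap N_i\subseteq H_i$. So (E1) applies.
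\item The interval $(\sigma_i,\kappa_i]$ meets at most $hL_i+2$ periods. By (E2), at most $(2L_i+4/h)s_i$ of the elements arrive in it.
\end{itemize}
Each of these elements has weight $1/s_i$. Hence $w(A)\leq\sum_{i=1}^h(7/h+2L_i)\leq9$.
\end{proof}

\appendix

\section{Formal Proof of the Reduction}\label{app:red}

\begin{proof}[Proof of Reduction~\ref{red:aided}]
Break ties between equal weights by independent random labels. Let $S$ be the set of elements that arrive by time $1/2$, and select none of them. Then follow one of two rules, each with probability $1/2$.
\begin{enumerate}
\item Select the first later element that is heavier than all elements of $S$.
\item If $S$ has no element of positive weight, select nothing. Otherwise, let $W$ be the largest weight in $S$, compute a base $I$ of $S$, and let $h=\lceil\log(4p|I|)\rceil$. Run the aided algorithm on the later elements with weight in $(2^{-h}W,W]$, rescaling their arrival times to $[0,1]$.
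\end{enumerate}
If the aided algorithm is order-oblivious, so is this one, because the two samples can be observed together.

Let $e^*$ be the heaviest element, and let $w^*=w(e^*)$, which we may assume is positive. With probability at least $1/4$, the element $e^*$ lies outside $S$ and the second heaviest element, if there is one, lies in $S$. So the first rule earns at least $w^*/4$ in expectation.

For the second rule, let $R=r(N)\leq\rho$, and fix an independent set $J$ of size $R$. Consider an element $e\in\OPT\setminus\{e^*\}$ with $w(e)>w^*/R$. With probability at least $1/8$, we have $e^*\in S$ and $e\notin S$, and at least half of $J\setminus\{e,e^*\}$ lies in $S$. In this event $W=w^*$ and
\[
2^h\geq4p|I|\geq4r(S)\geq4\max\{1,(R-2)/2\}\geq R .
\]
Hence $e$ is passed to the aided algorithm.

The elements of $\OPT$ that we did not consider weigh at most $2w^*$ in total. So the instance passed to the aided algorithm has expected optimum at least $(w(\OPT)-2w^*)/8$. Let $\alpha^*=\alpha(\lceil\log(4p\rho)\rceil)$. Since $|I|\leq\rho$, we always have $\alpha(h)\leq\alpha^*$. The expected weight selected is therefore at least
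\[
\frac{w^*}8+\frac{w(\OPT)-2w^*}{16\alpha^*}\geq\frac{w(\OPT)}{16\alpha^*}.\qedhere
\]
\end{proof}

\end{document}
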